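\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EG}{\mathbb E_{\rm G}}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\erfc}{\operatorname{erfc}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Full counting statistics of matrices with independent entries]{Universality of the full counting statistics of real and complex random matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

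\begin{abstract}
We prove that the full counting statistics of the real and complex Ginibre ensembles is shared by non-Hermitian random matrices whose independent entries have a smooth positive density with regular tails. Only two moments are matched, and the density need not be close to a Gaussian. Every cumulant of the number of eigenvalues in a domain with a boundary of finite length differs from its Ginibre value by at most a power of $\log N$, where the dimension $N$ is taken even in the real case. The domain may meet the edge of the spectrum and the real axis. For centred discs this determines all cumulants at their natural order $\sqrt N$, in the bulk and at the edge. The proof rests on an expansion of the joint law of all eigenvalues around the Ginibre law, valid in total variation up to an arbitrary power of $1/N$.
\end{abstract}

\maketitle

\section{Introduction}

The number of particles in a given region is one of the basic observables of a point process, and the collection of its cumulants is known as the full counting statistics (FCS). The second cumulant decides whether the process is hyperuniform \cite{TS}, and for free fermions the higher ones enter the entanglement entropy. A standard planar example is the complex Ginibre ensemble (GinUE), whose $N$ eigenvalues describe fermions in a rotating trap. For a centred disc, its cumulants of order $p\ge2$ live on the scale $\sqrt N$ of the perimeter, with explicit coefficients in the bulk and at the edge \cite{LMS,FL,Ch}.

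The universality of these coefficients can be tested by changing the confining potential, the symmetry class, or the law of the matrix entries. The first two changes preserve a determinantal or Pfaffian structure. Akemann, Byun, Ebke and Schehr \cite{ABES} showed that planar symplectic ensembles with radial potentials have the FCS of the GinUE. They conjectured the number variance of the real Ginibre ensemble (GinOE) and asked for its higher cumulants. Byun and Lee \cite{BL} have recently solved both problems, and found the same coefficients once more.

The third change leaves no integrable structure. For matrices with independent entries, the local correlation functions are universal \cite{TV,CESedge,MO,DY,Os} and smooth linear statistics are asymptotically Gaussian \cite{CESc,CESr}. For sharp counts in macroscopic bulk domains, Cipolloni, Erd\H{o}s and Kolupaiev \cite{CEK} bounded the variance by $N^{1-q+o(1)}$, with $q=1/40$ for complex and $q=1/106$ for real entries. Lachi\`eze-Rey \cite{LR} obtained a nearly optimal upper bound for discs with typical centres. We know of no result identifying a cumulant of order three or more at the scale $\sqrt N$. The difficulty is one of precision. The $p$-th cumulant is what remains after cancellations between moments of size $N^{p/4}$, so no comparison with a fixed polynomial error can reach all $p$.

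In this work we prove the universality of the FCS in this third direction, for real and complex entries with a smooth density. We show that, up to an error $N^{-D}$ in total variation with $D$ arbitrary, the whole spectrum is that of a Ginibre matrix reweighted by a function of finitely many traces. We then show that such a weight changes each cumulant by at most a power of $\log N$.

The comparison uses neither Hermitisation nor local laws. It starts from the fact that a vector field $[X,W]$ does not move the eigenvalues of $X$, so that its divergence is uncorrelated with every function of the spectrum, however irregular. We write the effect of changing the entry law as such a divergence plus a polynomial in traces. This is in the spirit of Stein's method \cite{St} and of Varadhan's decomposition for non-gradient systems \cite{Va}. We organise the computation by sums over injective labellings of graphs, as in \cite{Ja,Ma}. The step that allows laws far from the Gaussian is an approximate solution of a Sylvester equation, for which we use Shlyakhtenko's generalised circular elements \cite{Sh}.

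Section~\ref{sec:main} contains the statements. Section~\ref{sec:graph} sets up the graph expansion, and Section~\ref{sec:iso} constructs the vector fields. The joint law is expanded in Section~\ref{sec:law}, and the FCS is derived in Section~\ref{sec:fcs}. Open questions are collected in Section~\ref{sec:conc}. Appendix~\ref{app} gives the bound on the Ginibre kernels that we need.

\section{Main results}\label{sec:main}

Let $X=N^{-1/2}(x_{ab})_{a,b=1}^N$, where the $x_{ab}$ are independent with a common law $\mu$ on $\R$ ($\beta=1$) or on $\C$ ($\beta=2$). We write $\lambda_1,\dots,\lambda_N$ for the eigenvalues, $\E_\mu$ for the expectation, and $\EG$ for the expectation in the Ginibre ensemble with the same $\beta$. Let $\mathcal A$ be the class of smooth functions whose derivatives of every order $\ge0$ grow at most polynomially.

\begin{defi}
The law $\mu$ is called suitable if
\begin{enumerate}
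\item $\E x=0$ and $\E|x|^2=1$, and also $\E x^2=0$ if $\beta=2$;
\item it has a density $e^{-Q}$ with $Q\in\mathcal A$;
\item $x\cdot\nabla Q(x)\to\infty$ as $|x|\to\infty$.
\end{enumerate}
Its fourth cumulant is $\mathsf k:=\E|x|^4-1-2/\beta$.
\end{defi}

No symmetry or convexity is assumed. For example, any compactly supported law, convolved with a Gaussian of arbitrarily small fixed variance and normalised as in (1), is suitable.

\subsection{Full counting statistics}

Let $\NN(\Omega)$ be the number of eigenvalues in $\Omega$, and let $\NN_a$ be the number in the centred disc of radius $a$. A Borel set $\Omega\subset\C$, possibly depending on $N$, is called \emph{$L$-regular} if
\[
\operatorname{Area}\{z:\ |z|\le2,\ \operatorname{dist}(z,\partial\Omega)\le r\}\le Lr\qquad(N^{-1/2}\le r\le1).
\]
Examples are domains bounded by a rectifiable curve, and their real and non-real parts. Joint cumulants are denoted by $\kappa$.

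\begin{thm}[\textbf{Universality of the FCS}]\label{thm:fcs}
Let $\mu$ be suitable, and let $N$ be even if $\beta=1$. For every $p\ge1$ and $L>0$ there is a constant $C$ such that, for all $L$-regular sets $\Omega_1,\dots,\Omega_p$ and $N\ge3$,
\[
\big|\kappa_\mu\big(\NN(\Omega_1),\dots,\NN(\Omega_p)\big)-\kappa_{\rm G}\big(\NN(\Omega_1),\dots,\NN(\Omega_p)\big)\big|\le C(\log N)^C.
\]
\end{thm}

The next limits are known for the GinUE \cite{LMS,FL,Ch} and for the GinOE \cite{BL}. Theorem~\ref{thm:fcs} extends them at once.

\begin{cor}[\textbf{Bulk and edge limits for centred discs}]
Under the same assumptions, let $p\ge2$, let $\kappa_p(a)$ be the $p$-th cumulant of $\NN_a$, and put
\[
K_p(\mathcal S):=(-1)^{p+1}\int_{-\infty}^{\mathcal S}\operatorname{Li}_{1-p}\Big(-\frac{\erfc(-x)}{\erfc(x)}\Big)\,dx .
\]
\begin{itemize}
\item[\textup{(i)}] \textup{\textbf{Bulk:}} For fixed $a\in(0,1)$, we have $\kappa_p(a)/\sqrt{2N}\to(2/\beta)^{p-1}\,a\,K_p(\infty)$.
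\item[\textup{(ii)}] \textup{\textbf{Edge:}} For $a=1-\mathcal S/\sqrt{2N}$, we have $\kappa_p(a)/\sqrt{2N}\to(2/\beta)^{p-1}K_p(\mathcal S)$.
\end{itemize}
\end{cor}

\begin{rem}
For $\beta=1$, the limits in \cite{BL} for the joint cumulants of the real and non-real counts carry over as well. In particular, \cite[Conjecture~2.10]{ABES} holds for every suitable real law, along even $N$. A bound $o(1)$ should not be expected in Theorem~\ref{thm:fcs}: already for smooth test functions, the mean and variance contain terms of order one proportional to $\mathsf k$ \cite{CESc,CESr}.
\end{rem}

\subsection{The joint law of the eigenvalues}

Put $X_+=X$ and $X_-=X^*$. For a word $w$ in the signs $\pm$, let $X_w$ be the corresponding product and $T_w:=\tr X_w-\EG\tr X_w$. A \emph{trace polynomial} is a polynomial in a fixed finite set of the $T_w$, with degree and coefficients bounded uniformly in $N$. Two traces play a special role:
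\[
T=(T_1,T_2),\qquad T_1:=T_{+-},\qquad T_2:=T_{+-+-}-4T_{+-}.
\]
For $s\in[0,1]$, let $n_s$ be the Gaussian density on $\R^2$ with mean $(0,s\mathsf k)$ and covariance $\operatorname{diag}(2/\beta+s\mathsf k,\,4/\beta)$. Set
\[
\Theta(y):=\frac{n_1(y)}{n_0(y)}=\Big(1+\frac{\beta\mathsf k}{2}\Big)^{-1/2}\exp\Big(\frac{\beta^2\mathsf k\,y_1^2}{4(2+\beta\mathsf k)}+\frac{\beta\mathsf k}{4}y_2-\frac{\beta\mathsf k^2}{8}\Big).
\]

\begin{thm}[\textbf{Expansion in total variation to all orders}]\label{thm:law}
Let $\mu$ be suitable and $D>0$. For every sufficiently large constant $A$ there is a trace polynomial $P$ such that, with $R=A\sqrt{\log N}$,
\[
\E_\mu F=\EG\Big[F\,\Theta(T)\,1_{|T|\le R}\,\big(1+N^{-1/2}P\big)\Big]+O(N^{-D}),
\]
uniformly over all measurable functions $F$ of the spectrum with $|F|\le1$.
\end{thm}

The proof also gives a version in total variation of the four moment theorem of Tao and Vu \cite{TV}.

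\begin{prop}[\textbf{Matching moments}]\label{prop:match}
If two suitable laws have the same moments up to degree $k\ge4$, then the laws of the two spectra are at total variation distance $O(N^{2-\lceil(k+1)/2\rceil})$.
\end{prop}

\section{Graph expansion}\label{sec:graph}

\subsection{Functions of one entry}

Let $p_0,p_1$ be suitable densities and $k\ge4$. Put $\bar p_s=(1-s)p_0+sp_1$ and $\tilde p_s=p_0^{1-s}p_1^s$. Let $\zeta$ be a smooth cutoff equal to one on a large ball. Let $\varphi_\alpha$ be smooth functions supported in the unit ball and dual to the real monomials $x^\alpha$ of degree at most $k$. We interpolate by
\[
p_s:=\zeta\bar p_s+(1-\zeta)\tilde p_s+\sum_\alpha\varphi_\alpha\int(1-\zeta)(\bar p_s-\tilde p_s)\,x^\alpha\,dx .
\]
If the ball is large enough, the $p_s$ are suitable uniformly in $s\in[0,1]$. Their moments of degree at most $k$ are affine in $s$, and $h:=\partial_s\log p_s$ is bounded in $\mathcal A$.

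Until the end of Section~\ref{sec:law}, $\E$ refers to entries with density $p=p_s$. All functions of one entry will be bounded in $\mathcal A$ uniformly in $s$, all coefficients will be continuous in $s$, and all constants will be independent of $s$ and $N$.

Let $\partial,\bar\partial$ be the Wirtinger derivatives. For $\beta=1$ both mean $d/dx$, and $\bar x=x$. The commuting operators $\delta g=-\partial(pg)/p$ and $\bar\delta g=-\bar\partial(pg)/p$ satisfy $\E[f\,\delta g]=\E[g\,\partial f]$ and its conjugate. We write $\delta^\alpha$ for their monomials.

A function $g$ has \emph{order} $j$ if $\E[gP]=0$ for all polynomials $P(x,\bar x)$ of degree less than $j$. Thus $\delta$ and $\bar\delta$ raise the order by one, and multiplication by $x$ or $\bar x$ lowers it by one. The matching of two moments gives
\begin{equation}\label{eq:psi}
\delta1=\bar x+\psi,\qquad\bar\delta1=x+\bar\psi,\qquad\text{where $\psi$ has order $2$}.
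\end{equation}

\begin{lem}\label{lem:taylor}
For $g\in\mathcal A$ and $j\ge1$, there are constants $c_\alpha$ and functions $g_\alpha\in\mathcal A$ with
\[
g=\sum_{|\alpha|<j}c_\alpha\,\delta^\alpha1+\sum_{|\alpha|=j}\delta^\alpha g_\alpha .
\]
If $g$ has order $i$, then $c_\alpha=0$ for $|\alpha|<i$. In particular, a function of order $j$ equals $\delta\phi+\bar\delta\phi'$ with $\phi,\phi'$ of order $j-1$.
\end{lem}

\begin{proof}
For the expansion it suffices, by iteration, to treat $j=1$ and $\E g=0$. The field $u(x)=x\int_1^\infty(gp)(rx)\,r^{\beta-1}dr$ solves $\operatorname{div}u=-gp$ away from the origin. Suitability gives $p(rx)\le C_mr^{-m}p(x)$ for $r,|x|\ge1$ and every $m$. Hence all derivatives of $u/p$ grow at most polynomially at infinity. Cut off $u$ near the origin. The error in the equation is smooth, compactly supported and of integral zero. It is therefore the divergence of a smooth compactly supported field, obtained by integrating one coordinate at a time. The claim on the $c_\alpha$ follows by pairing with monomials of increasing degree.
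\end{proof}

We fix functions $\tau,\tau'$ of order $1$ with $\psi=\delta\tau+\bar\delta\tau'$.

\subsection{Graphs and series}

The edges of our graphs carry \emph{labels}. These are $x$ and $\bar x$, of order $1$, and further functions, each with an assigned order at least $2$. The further labels are introduced as needed, starting with those required to express $\psi,\tau,\tau'$ and their conjugates. The $i$-th one is scaled to have $L^2$ norm at most $2^{-i}$. Any function of order $j\ge1$ is then a combination of labels of order at least $j$. A graph with such a function on an edge stands for the corresponding combination of graphs, and the function $1$ stands for an absent edge.

Graphs are finite and directed, with loops allowed and at most one edge for each ordered pair of vertices. A \emph{closed} graph has no isolated vertex. A \emph{rooted} graph has a left and a right root, which may coincide, and only roots may be isolated. For a closed graph $G$ with $v=v(G)$ vertices and labels $g_e$, put
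\[
Z_G:=N^{-v/2}\sum_{\iota}\prod_{e}g_e(x_{\iota(e)}),
\]
where $\iota$ runs over injections of the vertices into $\{1,\dots,N\}$. For a rooted graph, $Z_G$ is the matrix whose $(a,b)$ entry is the same sum with the roots sent to $a$ and $b$.

The \emph{valence} $n_u$ of a vertex $u$ is the sum of the orders of the labels at $u$, with loops counted twice, plus the number of roots at $u$. The \emph{defect} of the graph is
\[
\sum_u\big(\lceil n_u/2\rceil-1\big).
\]

A \emph{series} is a formal sum $f=\sum c_GG$ over isomorphism classes, with coefficients that may depend on $N$ and $s$. Put $Z_f=\sum c_GZ_G$ and
\[
\|f\|_\vartheta^2:=\sum_Ge^{\vartheta v(G)}|c_G|^2\,|\mathrm{Aut}\,G| .
\]
We call $f$ \emph{admissible} if, uniformly in $N$ and $s$, it uses finitely many labels, contains finitely many graphs of any given defect, and has $\|f\|_\vartheta$ bounded for some $\vartheta>0$. For each $N$ the sum $Z_f$ is finite. We say that $f$ has defect $\ge k$ if all its graphs do.

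For closed series,
\begin{equation}\label{eq:L2}
\|Z_f\|_{L^2}\le\|f\|_0 .
\end{equation}
Indeed, if the labels were orthonormal, the $Z_G$ would be orthogonal with $\E|Z_G|^2\le|\mathrm{Aut}\,G|$. By our scaling, the constant $1$ and the actual labels are the images of an orthonormal family under a contraction, and the $N^2$-th tensor power of a contraction is a contraction.

A linear operation on graphs is \emph{local} if it has bounded coefficients and alters only boundedly many vertices, together with the roots and edges among them. With finitely many labels, a graph with $v$ vertices then has at most $C(v+1)^C$ images and preimages. The size of the automorphism group changes by at most such a factor, as one sees by fixing the altered vertices. By Schur's test, a local operation is bounded from $\|\cdot\|_\vartheta$ to $\|\cdot\|_{\vartheta/2}$. It changes the defect by a bounded amount, so it preserves admissibility.

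\subsection{Multiplication, divergence and trace}

A \emph{step} $+$ from $u$ to $u'$ is an edge $(u,u')$ labelled $x$. A step $-$ is an edge $(u',u)$ labelled $\bar x$. For a rooted graph $G$, the graph $\sigma\cdot G$ has a new vertex as its left root, joined to the old left root by a step $\sigma$. Similarly, $G\cdot\sigma$ has a step $\sigma$ from the old right root to a new one. Iterating defines $p\cdot G\cdot q$ for words $p,q$. Let
\[
\mathsf L_\sigma G:=\begin{cases}\sigma\cdot G+G'&\text{if }G=(-\sigma)\cdot G',\\ \sigma\cdot G&\text{otherwise}.\end{cases}
\]
Define $\mathsf R_\sigma$ in the same way on the right, and put $\ad_\sigma:=\mathsf L_\sigma-\mathsf R_\sigma$. For a matrix-valued function $V$, let
\[
\delta_+V:=\sum_{a,b}\delta_{ab}V_{ab},\qquad\delta_-V:=\sum_{a,b}\bar\delta_{ba}V_{ab},
\]
where $\delta_{ab}$ acts on the variable $x_{ab}$.

\begin{lem}\label{lem:ops}
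Let $W$ be an admissible rooted series of defect $\ge k$. The following hold with admissible series on the right.
\begin{itemize}
\item[\textup{(i)}] $X_\sigma Z_W=Z_{\mathsf L_\sigma W}+N^{-1/2}Z_{W'}$, where $\mathsf L_\sigma W$ has defect $\ge k$ and $W'$ has defect $\ge k-1$. The same holds for $Z_WX_\sigma$ with $\mathsf R_\sigma$.
\item[\textup{(ii)}] $\delta_\sigma Z_W=Z_f$, where $f$ has defect $\ge k$.
\item[\textup{(iii)}] $N^{-1/2}\tr Z_W=Z_f+N^{-1/2}Z_{f'}$, where $f$ and $f'$ have defect $\ge k$ and $\ge k-1$. Graphs with distinct roots contribute zero.
\end{itemize}
\end{lem}

\begin{proof}
All three operations will be seen to be local, so consider one graph $G$ with $v$ vertices and left root $l$.

For (i), take $\sigma=+$; the other cases are symmetric. In $N^{-1/2}\sum_cx_{ac}(Z_G)_{cb}$, the terms in which $a$ is a new index give $Z_{+\cdot G}$. Otherwise $a$ is the index of a vertex $u$. The root then moves to $u$, the function on $(u,l)$ is multiplied by $x$, and a factor $N^{-1/2}$ remains. The valence of $l$ drops by at most two and no other valence drops, so the defect drops by at most one. The only exception arises when the product on $(u,l)$ has a constant part which leaves $l$ isolated and no longer a root. This happens exactly when $G=(-)\cdot G'$. Summing over the index of $l$ then gives $(1-(v-1)/N)Z_{G'}$, and $G'$ has the defect of $G$.

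In (ii), the roots are forgotten and $\delta$ or $\bar\delta$ is applied to the function on the edge between them. No valence drops.

In (iii), only coinciding roots contribute. An isolated root is deleted, with a factor $1-(v-1)/N$. Otherwise the roots are forgotten, one valence drops by two, and the factor $N^{-1/2}$ remains.
\end{proof}

\section{Integration by parts along isospectral directions}\label{sec:iso}

\subsection{An approximate Sylvester equation}

Let $\mathcal F$ be the Hilbert space with the words in $\pm$ as an orthonormal basis, and let $a_\sigma$ be the isometry that prefixes $\sigma$. On $\mathcal F\otimes\mathcal F$ put
\[
\ad_\sigma:=(a_\sigma+a_{-\sigma}^*)\otimes1-1\otimes(a_\sigma+a_{-\sigma}^*).
\]
We write $\one$ for the empty word or the pair of empty words, and $V_m$ for the part of $V\in\mathcal F\otimes\mathcal F$ of total length $m$.

\begin{lem}\label{lem:syl}
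For every $\varepsilon>0$ there is a finitely supported $U$ such that $V=\one-\ad_\sigma U$ satisfies
\[
V_0=0,\qquad\sum_m(m+1)\|V_m\|^2\le\varepsilon^2 .
\]
\end{lem}

\begin{proof}
Let $0<t<1$, and let $b=a_\sigma+t\,a_{-\sigma}^*$ be a generalised circular element \cite{Sh}. Put $B=b\otimes1-1\otimes b$ and $\varphi(\cdot)=\langle\one,\cdot\,\one\rangle$. On monomials in $b,b^*$, the state $\varphi$ is a sum over non-crossing pairings, with weight $1$ for a pair $(b^*,b)$ and $t^2$ for a pair $(b,b^*)$. Moving the first factor to the end reverses only its own pair. Hence $\varphi(bP)=t^2\varphi(Pb)$, and therefore $\varphi(BP)=t^2\varphi(PB)$, for polynomials $P$ in the respective operator and its adjoint.

Thus $\varphi((BB^*)^n)=t^2\varphi((B^*B)^n)$ for $n\ge1$, and the two spectral measures are proportional on $(0,\infty)$. Denoting orthogonal projections by $\Pi$, we get
\begin{equation}\label{eq:index}
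\|\Pi_{\overline{\operatorname{Ran}B}}\one\|^2=t^2\,\|\Pi_{(\ker B)^\perp}\one\|^2 .
\end{equation}
The same argument gives $\|\Pi_n\one\|\le t^n$, where $\Pi_n$ projects onto the range of $b^n$.

If $B\xi=0$, then $(b^n\otimes1)\xi=(1\otimes b^n)\xi$, so $(b^n\otimes(1-\Pi_n))\xi=0$. Since $b$ is bounded below by $1-t$, this forces $\xi=(1\otimes\Pi_n)\xi$. Hence $|\langle\one,\xi\rangle|\le t^n\|\xi\|$ for all $n$, and $\one\perp\ker B$. By \eqref{eq:index}, the squared distance from $\one$ to the range of $B$ is $1-t^2<2(1-t)$.

Conjugating $\ad_\sigma$ by the operator that multiplies length $m$ by $t^{-m/2}$ gives $t^{-1/2}B$. So there is $V^t=\one-\ad_\sigma U^t$, with $U^t$ finitely supported, such that $\sum_mt^{-m}\|V^t_m\|^2\le2(1-t)$. As $(m+1)t^m\le(1-t)^{-1}$, we obtain
\[
\sum_m(m+1)\|V_m^t\|^2\le2,\qquad\|V^t\|\to0\quad(t\to1).
\]
Hence $V^t\to0$ weakly in the norm with weights $m+1$. By Mazur's lemma, some convex combination $V=\one-\ad_\sigma U$ is arbitrarily small in that norm. If $V_0=c\one$, replace $U$ by $U/(1-c)$, which replaces $V$ by $(V-V_0)/(1-c)$.
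\end{proof}

\subsection{Graphs of positive defect}

A \emph{core} is a rooted graph with distinct roots, each incident to at least two edges. A \emph{dressed core} is a graph $p\cdot\Phi\cdot q$ with $\Phi$ a core. The operators $\mathsf L_\sigma$ and $\mathsf R_\sigma$ act on it only through $p$ and $q$. If we write it as $(p\otimes q^{\rm rev})\#\Phi$, then $\ad_\sigma(U\#\Phi)=(\ad_\sigma U)\#\Phi$. Put
\[
\mathcal D_\sigma W:=\delta_\sigma Z_{\ad_\sigma W},\qquad\mathcal U:=\mathcal D_++\mathcal D_- .
\]

\begin{prop}\label{prop:div}
Let $f$ be an admissible closed series of defect $\ge k\ge1$. There are admissible rooted series $W_+,W_-,W_0$ of defect $\ge k$, with $W_\pm$ consisting of dressed cores, such that
\[
Z_f=\mathcal D_+W_++\mathcal D_-W_-+\mathcal UW_0 .
\]
\end{prop}

\begin{proof}
We use two further steps from $u$ to $u'$. The step $\psi_+$ is an edge $(u',u)$ carrying $\psi$, and $\psi_-$ is an edge $(u,u')$ carrying $\bar\psi$. Let $G$ have distinct roots and let $w$ be a sequence of at least two steps. We write $G[w]$ for the value $Z$ of the closed graph obtained by joining the right root to the left root by a new path $w$. By \eqref{eq:psi}, if $p,q$ are not both empty, then
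\begin{equation}\label{eq:close}
\delta_\sigma Z_{p\cdot G\cdot q}=G[q(-\sigma)p]+G[q\psi_\sigma p].
\end{equation}

Now let $G$ be any rooted graph whose left root has valence at least $3$, and put $W=G\cdot(-\sigma)$. No step of $W$ can be removed on the left, and only $\mathsf R_\sigma$ removes one on the right. In the remaining terms of $\mathcal UW$, the four paths without $\psi$ given by \eqref{eq:close} cancel in pairs. Hence
\begin{equation}\label{eq:rot}
\delta_\sigma Z_G=-\,\mathcal UW+\sum_{\sigma'=\pm}\big(W[\psi_{\sigma'}\sigma']-W[\sigma'\psi_{\sigma'}]\big).
\end{equation}
If instead the right root has valence at least $3$, the same holds with $W=(-\sigma)\cdot G$ and the opposite sign on the right-hand side.

\emph{Step 1: reduction to cores.} In each graph of $f$, choose a vertex of valence at least $3$ and an edge at it. Write the label of this edge as $\delta\phi+\bar\delta\phi'$ by Lemma~\ref{lem:taylor}, and take its endpoints as roots. The graph becomes a combination of terms $\delta_\sigma Z_G$, to which \eqref{eq:rot} or its mirror image applies. On each new edge carrying $\psi$ or $\bar\psi$, do the same with $\psi=\delta\tau+\bar\delta\tau'$. The resulting rooted graphs are cores, because $\tau,\tau'$ have mean zero and both endpoints have another edge. These operations are local and lower no valence. It therefore suffices to treat $\sum_\sigma\delta_\sigma Z_{\Phi_\sigma}$, where $\Phi_\pm$ are admissible series of cores of defect $\ge k$.

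\emph{Step 2: one round.} Let $\Phi$ be a core, and take $U,V$ from Lemma~\ref{lem:syl}. By \eqref{eq:close},
\[
\delta_\sigma Z_\Phi=\mathcal D_\sigma(U\#\Phi)+\sum_{p,q}V_{p,q}\,\Phi[q\psi_\sigma p]+\sum_wr_w\Phi[w],
\]
where $V_{p,q}$ is the coefficient of $p\otimes q^{\rm rev}$ and $\sum_wr_ww=\sum V_{p,q}\,q(-\sigma)p$. A word of length $m+1$ arises from at most $m+1$ pairs $(p,q)$, so $\sum|r_w|^2\le\varepsilon^2$.

For $w=w'(-\sigma'')$, we have $\Phi[w]=\delta_{\sigma''}Z_{\Phi\cdot w'}-\Phi[w'\psi_{\sigma''}]$. By \eqref{eq:rot},
\[
\Phi[w]=-\,\mathcal U(\Phi\cdot w)-\Phi[w'\psi_{\sigma''}]+\sum_{\sigma'}\big(\Phi[w\psi_{\sigma'}\sigma']-\Phi[w\sigma'\psi_{\sigma'}]\big).
\]
Every remaining path has exactly one edge carrying $\psi$ or $\bar\psi$. As in Step~1, we write that edge as a divergence and take its endpoints as the new roots. This defines a linear map $\mathcal M$ on pairs $\boldsymbol\Phi=(\Phi_+,\Phi_-)$ of series of cores, such that
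\begin{equation}\label{eq:round}
\sum_\sigma\delta_\sigma Z_{\Phi_\sigma}=\sum_\sigma\mathcal D_\sigma(\mathcal W_\sigma\boldsymbol\Phi)+\mathcal U(\mathcal W_0\boldsymbol\Phi)+\sum_\sigma\delta_\sigma Z_{(\mathcal M\boldsymbol\Phi)_\sigma}.
\end{equation}
Here $\mathcal W_\pm$ and $\mathcal W_0$ are local operations that only dress cores.

\emph{Step 3: contraction.} The map $\mathcal M$ attaches to a core $\Phi$ a path $\omega$ with a marked edge. The coefficients of the paths have $\ell^2$ norm at most $C\varepsilon$, where $C$ depends only on $\tau,\tau'$. The interior vertices of $\omega$ have two edges and its endpoints have at least three. So the path can be recovered from the new graph, up to its direction, by walking away from the marked edge. Thus at most two pairs $(\Phi,\omega)$ give the same graph, and its automorphism group is that of $\Phi$.

If $\mathcal M$ adds at most $m_0$ vertices, its norm for $\|\cdot\|_\vartheta$ is therefore at most $C'\varepsilon e^{\vartheta m_0/2}$, with $C'$ independent of $\varepsilon$. Choose first $\varepsilon$ and then $\vartheta$ so that this is less than $1$. Each application of $\mathcal M$ adds a vertex of valence at least $3$, and so raises the defect. Hence $\sum_{j\ge0}\mathcal M^j\boldsymbol\Phi$ is admissible. Summing \eqref{eq:round} over the iterates proves the claim, since for fixed $N$ the last term vanishes after $N$ rounds.
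\end{proof}

\subsection{The basic estimate}

Let $\mathbf T$ be any fixed finite list of real and imaginary parts of the $T_w$. Let $H=F\chi(\mathbf T)$, where $\chi\in\mathcal A$ and $F$ is a bounded measurable function of the spectrum. We denote by $\OO_k$ any finite sum
\[
N^{-k/2}\sum_\alpha\E\big[F\,\partial^\alpha\chi(\mathbf T)\,Z_{f_\alpha}\big],
\]
where the $f_\alpha$ are admissible closed series independent of $F$ and $\chi$. By \eqref{eq:L2},
\begin{equation}\label{eq:Ok}
|\OO_k|\le CN^{-k/2}\sum_{|\alpha|\le C}\|F\,\partial^\alpha\chi(\mathbf T)\|_{L^2}.
\end{equation}

\begin{prop}\label{prop:basic}
If $f$ is an admissible closed series of defect $\ge k$, then $\E[HZ_f]=\OO_k$.
\end{prop}

\begin{proof}
Let $W$ be a matrix with entries in $\mathcal A$. The derivations $\sum[X,W]_{ab}\partial_{ab}$ and $\sum[X^*,W]_{ab}\bar\partial_{ba}$ annihilate the coefficients of the characteristic polynomial and their conjugates. Their sum also annihilates every $T_w$. Integration by parts gives
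\begin{equation}\label{eq:ibp}
\begin{gathered}
\E\big[H\,\delta_\sigma[X_\sigma,W]\big]=\sum_i\E\big[F\,\partial_i\chi(\mathbf T)\,N^{-1/2}\tr(Q_{i,\sigma}W)\big],\\
\sum_\sigma\E\big[H\,\delta_\sigma[X_\sigma,W]\big]=0,
\end{gathered}
\end{equation}
where the $Q_{i,\sigma}$ are fixed polynomials in $X,X^*$. This holds first when $F$ is a smooth compactly supported function of those coefficients. No derivative of $F$ appears, so it extends to bounded measurable $F$.

We argue by induction on $k$, the case $k=0$ being trivial. Apply Proposition~\ref{prop:div}. By Lemma~\ref{lem:ops}, replacing each $Z_{\ad_\sigma W}$ by $[X_\sigma,Z_W]$ costs $N^{-1/2}Z_{f'}$, where $f'$ has defect $\ge k-1$. By \eqref{eq:ibp}, the term with $W_0$ then vanishes. For the other two, Lemma~\ref{lem:ops} gives a finite sum
\[
N^{-1/2}\tr(Q_{i,\sigma}Z_{W_\sigma})=\sum_{j\ge1}N^{-j/2}Z_{f_j},
\]
where $f_j$ has defect $\ge k-j$. There is no term with $j=0$, because the operators $\mathsf L_\pm$ preserve dressed cores, whose roots are distinct. The induction hypothesis completes the proof.
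\end{proof}

The function $H$ is invariant under permutations of the indices. So for a product of functions of positive order of distinct fixed entries, in which the index $u$ has valence $n_u$,
\begin{equation}\label{eq:mono}
\E\Big[H\prod_eg_e(x_e)\Big]=\OO_k,\qquad k=\sum_u\lceil n_u/2\rceil .
\end{equation}

\section{Expansion of the joint law}\label{sec:law}

Differentiating the product density gives
\begin{equation}\label{eq:ds}
\partial_s\E H=N(N-1)\,\E[Hh(x_{12})]+N\,\E[Hh(x_{11})].
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
Here $h$ has order $k+1$. Take $\chi=1$ and apply \eqref{eq:mono} and \eqref{eq:Ok} to \eqref{eq:ds}.
\end{proof}

From now on $p_0$ is Gaussian and $p_1$ is the density of $\mu$. Then $h$ has order $3$, and $v_s:=\operatorname{Var}|x|^2=2/\beta+s\mathsf k>0$.

We use two elementary facts. First, all moments of the $T_w$ are bounded in $N$ and $s$, by the usual count of closed walks, cf.\ \cite[Section~2.1]{AGZ}. Second, a permutation invariant polynomial in the entries, of bounded degree and bounded $L^2$ norm, is a combination of finitely many $Z_G$ with bounded coefficients. This follows by expanding it in the orthonormal polynomials of $p_s$.

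\subsection{Reduction to traces}

For a polynomial $\mathsf P$ in finitely many of the $\partial_{ab},\bar\partial_{ab}$, put $\langle\mathsf P\rangle=\E[H\,\mathsf P(\delta)1]$, where each derivative is replaced by the corresponding $\delta_{ab}$ or $\bar\delta_{ab}$. The valence of an index in a monomial is its number of occurrences.

\begin{lem}\label{lem:avg}
Let $I$ be a fixed set of at least two indices. Suppose that all monomials of $\mathsf P$ have total valence $n_I$ on $I$, and valence $n_u$ at each $u\notin I$. If the average of $\mathsf P$ under conjugation by $SO(I)$ (for $\beta=1$) or $SU(I)$ (for $\beta=2$) vanishes, then $\langle\mathsf P\rangle=\OO_k$ with
\[
k=\lceil(n_I+3)/2\rceil+\sum_{u\notin I}\lceil n_u/2\rceil .
\]
\end{lem}

\begin{proof}
The matrices $\alpha$ with zero diagonal generate the Lie algebra of the group. Hence $\mathsf P$ is a sum of commutators $[L,\mathsf P']$, where $L$ is a vector field $\dot x=[\alpha,x]$ with such an $\alpha$, and $\mathsf P'$ has the same valences as $\mathsf P$. Let $L^*$ be the transpose of $L$ with respect to $\E$. Since $H$ is invariant, $\E[HL^*g]=0$ for $g\in\mathcal A$. Therefore
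\[
\langle[L,\mathsf P']\rangle=\E[H\,\mathsf P'(\delta)L^*1].
\]
By \eqref{eq:psi} and the invariance of $\tr XX^*$, the function $L^*1$ is a combination of the sums $\sum_b\psi(x_{cb})x_{c'b}$ and $\sum_b\psi(x_{bc})x_{bc'}$, with $c\ne c'$ in $I$, and of their conjugates. Each term adds at least $3$ to the valence on $I$. A new index $b$ has valence $3$, so it contributes a factor $N^{-1}$ in \eqref{eq:mono}, which compensates for the sum over $b$. The other values of $b$ are bounded in number.
\end{proof}

Call a monomial \emph{balanced} if it is invariant under conjugation by diagonal orthogonal ($\beta=1$) or diagonal unitary ($\beta=2$) matrices. If it is not, let $I$ consist of an offending index and a new one. Lemma~\ref{lem:avg} then improves the value of $k$ in \eqref{eq:mono} by at least one.

\begin{lem}\label{lem:traces}
Every expression $\OO_k$ equals a finite sum $N^{-k/2}\sum_\alpha\E[F\,\partial^\alpha\chi(\mathbf T)P_\alpha]$, with trace polynomials $P_\alpha$, plus an expression $\OO_{k+1}$.
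\end{lem}

\begin{proof}
An admissible series has finitely many graphs of defect zero. By Proposition~\ref{prop:basic}, it thus suffices to show for each closed graph $G$ that $\E[HZ_G]=\E[HP]+\OO_1$ with a trace polynomial $P$. We use induction on $v=v(G)$.

Expand each label by Lemma~\ref{lem:taylor} with $j=3$. Up to $\OO_1$, this leaves terms $N^{v/2}\langle\mathsf P\rangle$, where $\mathsf P$ is a balanced monomial with all valences equal to $2$. Such a monomial is a disjoint union of cycles. Replace $\partial_{ab}$ by $\bar x_{ab}$ and $\bar\partial_{ab}$ by $x_{ab}$. These cycles then spell words $w_1,\dots,w_q$.

The graph expansion of $\prod_iT_{w_i}$ consists of one graph $G'$ with $v$ vertices, and a bounded combination of smaller graphs. The edges of $G'$ carry $x$ or $\bar x$, except for isolated edges, which carry $|x|^2-1$. The coefficient of $\delta\bar\delta1$ in the expansion of $|x|^2-1$ is $\beta v_s/2$, as one sees by pairing with $|x|^2$. Expanding the labels of $G'$ as before therefore gives
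\begin{equation}\label{eq:cycle}
\E[HZ_{G'}]=(\beta v_s/2)^m\,N^{v/2}\langle\mathsf P\rangle+\OO_1,
\end{equation}
where $m$ is the number of isolated edges. The smaller graphs are covered by the induction hypothesis.
\end{proof}

\subsection{The leading term}

Put $y_{ab}=|x_{ab}|^2-1$. Separating equal rows and equal columns in $\tr(XX^*)^2$ gives
\begin{equation}\label{eq:T}
T_1=\frac1N\sum_{a,b}y_{ab},\qquad T_2=Z+s\mathsf k+\mathcal R,\qquad Z:=\frac1{N^2}\sum_{a\ne c,\ b\ne d}x_{ab}\bar x_{cb}x_{cd}\bar x_{ad}.
\end{equation}
Here $\mathcal R$ is the centred version of
\[
\frac1{N^2}\Big(\sum_a\Big(\sum_by_{ab}\Big)^2+\sum_b\Big(\sum_ay_{ab}\Big)^2-\sum_{a,b}|x_{ab}|^4\Big),
\]
so it is $O(N^{-1/2})$ in every $L^q$. In particular, for $s=0$ the covariance of $T$ is that of $n_0$ up to $O(N^{-1/2})$.

\begin{lem}\label{lem:lead}
We have $\partial_s\E H=\E[H\,\partial_s\log n_s(T)]+\OO_1$.
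\end{lem}

\begin{proof}
The diagonal term in \eqref{eq:ds} is $N\OO_3=\OO_1$. In the other term, expand $h$ by Lemma~\ref{lem:taylor} with $j=5$. The remainder and the unbalanced terms give $N^2\OO_5=\OO_1$. With $\mathsf D_{ab}=\partial_{ab}\bar\partial_{ab}$, the only balanced term is $\mathsf D_{12}^2$. Pairing with $|x|^4$ shows that its coefficient is $\mathsf k/24$ for $\beta=1$ and $\mathsf k/4$ for $\beta=2$.

Let $\mathsf K=\partial_{12}\bar\partial_{32}\partial_{34}\bar\partial_{14}$, and let $Y$ be the submatrix with rows $1,3$ and columns $2,4$. The operator
\[
\mathsf D_{12}^2-(1+2/\beta)\big(\mathsf D_{12}\mathsf D_{34}+(2/\beta)\mathsf K\big)
\]
annihilates $(\tr YY^*)^2$ and $\tr(YY^*)^2$. These span the quartic forms invariant under orthogonal or unitary changes of the rows and of the columns of $Y$. So the average of the operator under this group vanishes. The group embeds in $SO(5)$ or $SU(5)$, and Lemma~\ref{lem:avg} shows that the operator contributes $\OO_6$. Hence
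\[
\partial_s\E H=\mathsf kN^2\Big(\frac{\beta^2}8\langle\mathsf D_{12}\mathsf D_{34}\rangle+\frac\beta4\langle\mathsf K\rangle\Big)+\OO_1 .
\]
The graphs $G'$ of these two monomials have values $T_1^2-v_s$ and $T_2-s\mathsf k$, up to polynomials of $L^2$ norm $O(N^{-1/2})$. By \eqref{eq:cycle}, the last display equals
\[
\mathsf k\,\E\Big[H\Big(\frac{T_1^2-v_s}{2v_s^2}+\frac\beta4(T_2-s\mathsf k)\Big)\Big]+\OO_1,
\]
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
We first show that, for each fixed $A$,
\begin{equation}\label{eq:tail}
\mathbb P_\mu(|T|>R/3)=O(N^{-cA^2}),
\end{equation}
with $c>0$ independent of $A$. Exposing the rows one at a time writes $T_1$ and $Z$ as sums of $N$ martingale differences. Each is $O(N^{-1/2})$ in every $L^q$, and has conditional variance at most $CN^{-1}+CN^{-2}\tr(XX^*)^2$. Outside an event of probability smaller than any power of $N$, all differences are at most $N^{-1/4}$, the conditional variances have a bounded sum, and $|\mathcal R|\le1$. Freedman's inequality \cite{Fr} gives \eqref{eq:tail}.

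Let $\chi$ be a function on $\R^2$ supported in $|y|\le3R$, with each derivative bounded uniformly in $N$. For a trace polynomial $P$, put
\[
\Psi_s(\chi,P):=\E\Big[F\,\frac{n_1}{n_s}(T)\,\chi(T)\,P\Big].
\]
On the support of $\chi$ we have $n_1/n_s\le N^{CA^2}$, and derivatives of this ratio only produce polynomial factors. Its $s$-derivative cancels the main term in Lemma~\ref{lem:lead}. Repeated use of Lemma~\ref{lem:traces}, followed by \eqref{eq:Ok}, gives for any $D'$
\[
\partial_s\Psi_s(\chi,P)=N^{-1/2}\sum_\alpha\Psi_s(\partial^\alpha\chi,P_{\alpha,s})+O(N^{-D'}).
\]
Expand the $P_{\alpha,s}$ in monomials, integrate in $s$, and iterate. Each iteration gains $N^{-1/2}$, while every $\Psi_s$ is $O(N^{CA^2})$. After finitely many iterations,
\begin{equation}\label{eq:duh}
\Psi_1(\chi,1)=\Psi_0(\chi,1)+N^{-1/2}\sum_\alpha\Psi_0(\partial^\alpha\chi,P_\alpha)+O(N^{-D'}).
\end{equation}
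The same holds, with other polynomials, when $0$ and $1$ are interchanged.

Apply the interchanged version with $F=1$ and with $\chi\ge0$ equal to one on $R/2\le|y|\le2R$ and zero on $|y|\le R/3$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:shell}
\EG\big[\Theta(T)\,1_{R/2\le|T|\le2R}\big]=O(N^{-cA^2}),
\end{equation}
with a smaller $c$. Inserting the modulus of a trace polynomial costs at most a factor $N$, since it exceeds $N$ with probability smaller than any power of $N$.

Finally, apply \eqref{eq:duh} with $\chi$ equal to one on $|y|\le R$ and zero on $|y|\ge2R$. For large $A$, \eqref{eq:tail} shows that the left-hand side is $\E_\mu F+O(N^{-D})$. By \eqref{eq:shell}, on the right we may drop the terms with $\alpha\ne0$ and replace $\chi$ by $1_{|y|\le R}$.
\end{proof}

\section{Full counting statistics}\label{sec:fcs}

It remains to show that the weight in Theorem~\ref{thm:law} hardly affects the cumulants. In this section $X$ is a Ginibre matrix unless stated otherwise, $N$ is large (and even if $\beta=1$), and $\ell:=(\log N)^2$.

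\subsection{Cumulants of linear statistics}

We consider $\sum_ig(\lambda_i)$ for three types of functions $g$:
\begin{itemize}
\item[(I)] indicators of $L$-regular sets;
\item[(L)] functions with bounded supremum and Lipschitz norms;
\item[(B)] measurable functions bounded by $C/N$.
\end{itemize}

\begin{lem}\label{lem:lin}
Let $2\le n\le3\ell$, and let $\kappa$ be the joint cumulant of $n$ such statistics.
\begin{itemize}
\item[\textup{(i)}] If $r$ of the functions are radial of type \textup{(L)} and $r'$ others are of type \textup{(B)}, then $|\kappa|\le\ell^{Cn}N^{1-r/2-r'}$.
\item[\textup{(ii)}] If at least one function is of type \textup{(L)} or \textup{(B)}, then $|\kappa|\le\ell^{Cn}$.
\end{itemize}
\end{lem}

\begin{proof}
We use the variable $z=\sqrt N\lambda$. For $\beta=1$ we symmetrise the functions and fold the spectrum onto the closed upper half plane, where the reference measure is area plus length on $\R$.

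Let $\nu$ be the $n$-th cumulant measure of the eigenvalue counting measure. It is symmetric. Its integral over any one variable vanishes, because the total number of eigenvalues is fixed. Hence
\begin{equation}\label{eq:diff}
\kappa=-\frac12\int\prod_{i=1}^2\big(g_i(z_1)-g_i(z_2)\big)\prod_{i=3}^n\big(g_i(z_i)-g_i(z_1)\big)\,d\nu .
\end{equation}
By the one-point densities \cite[Section~2]{ABES}, an eigenvalue with $|z|>\sqrt N+\ell$ occurs with probability $O(e^{-c\ell^2})$. Errors $N^{Cn}e^{-c\ell^2}$ are negligible for the stated bounds, so we restrict to $|z_i|\le\sqrt N+\ell$.

For a determinantal or Pfaffian process, $\nu$ is a sum of at most $(Cn)^{Cn}\le\ell^{C'n}$ terms. In each, some variables are identified, and the density of the rest is a product of kernel entries along one cycle through all of them. Let $\mathcal E=\{z:||z|-\sqrt N|\le3\ell\}$. By Appendix~\ref{app}, each kernel entry is at most
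\begin{equation}\label{eq:kernel}
C\ell\big(K_0(z,w)+\eta(z)\eta(w)\big)+Ce^{-c\ell^2},
\end{equation}
where
\[
K_0(z,w)=1_{|z-w|\le\ell}+\frac{1_{\mathcal E}(z)1_{\mathcal E}(w)}{1+|z-w|},\qquad\eta(z)=\frac{1_{\mathcal E}(z)}{\sqrt{1+|\operatorname{Im}z|}} .
\]
We discard the last term of \eqref{eq:kernel}, and call the resulting majorant $\bar\nu$. Note that $\sup_z\int K_0(z,\cdot)$ and $\int\eta^2$ are at most $\ell^C$. Let $d$ be the diameter of $\{z_1,\dots,z_n\}$. For any set $U$,
\begin{equation}\label{eq:diam}
\int1_U(z_1)\,(1+d)\,d\bar\nu\le\ell^{Cn}\big(|U|+\sqrt N\big).
\end{equation}
Indeed, a cycle containing a factor $\eta(z)\eta(w)$ has integral at most $\ell^{Cn}$ by Schur's test, and $d\le C\sqrt N$. In a cycle of factors $K_0$, bound $1+d$ by the sum of $1+|z-w|$ over its bonds. Since $(1+|z-w|)K_0\le2+\ell$, the chosen bond can be deleted, and the remaining path is integrated from its ends towards $z_1$.

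On the support of $\bar\nu$, the moduli $|z_i|$ differ by at most $6n\ell$. So each radial function of type (L) contributes a factor $Cn\ell N^{-1/2}$ in \eqref{eq:diff}. The total mass of $\bar\nu$ is at most $\ell^{Cn}N$, which proves (i).

For (ii), by (i) we may assume that no function is of type (B). One factor in \eqref{eq:diff} is at most $Cd/\sqrt N$. Let $U$ be the $4n\ell$-neighbourhood of the circle $|z|=\sqrt N$ and of the rescaled boundaries of the sets involved, folded if $\beta=1$. Then $|U|\le\ell^C\sqrt N$, and \eqref{eq:diam} bounds the part $z_1\in U$. If $z_1\notin U$, then $d\le n\ell$. A second factor in \eqref{eq:diff} then vanishes if it is of type (I), and is at most $Cn\ell N^{-1/2}$ if it is of type (L).
\end{proof}

\subsection{Traces conditioned on the spectrum}

Let $\mathcal B$ be the set of polynomials, with bounded degree and coefficients, in boundedly many centred statistics of types (L) and (B). By Lemma~\ref{lem:lin}, these statistics are respectively $O(\ell^C)$ and $O(\ell^CN^{-1/2})$ in each $L^q$. The event $\mathcal G=\{\max_i|\lambda_i|\le3\}$ has probability $1-O(e^{-cN})$.

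\begin{lem}\label{lem:cond}
On $\mathcal G$, consider the joint cumulant, conditional on the spectrum $\lambda$, of $r$ traces $T_w$ of bounded length.
\begin{itemize}
\item[\textup{(i)}] For $r\ge2$ it is at most $(Cr)^{Cr}N^{1-r/2}$ in modulus.
\item[\textup{(ii)}] For fixed $r\ge1$ it equals an element of $\mathcal B$.
\item[\textup{(iii)}] We have $\EG[T|\lambda]=S+B_1$ and $\Cov(T|\lambda)=\Gamma+B_2$. The components of $S$ are centred statistics of radial functions of type \textup{(L)}, and $\Gamma\ge0$ is deterministic. The entries of $B_1,B_2$ lie in $\mathcal B$ and are $O(N^{-1/3})$ in each $L^q$.
\end{itemize}
\end{lem}

\begin{proof}
We use the Schur decomposition, see \cite{Ed} for $\beta=1$. Given the spectrum in any order, $X$ is unitarily or orthogonally conjugate to a matrix distributed as $\Lambda+M$. Here $\Lambda$ is block diagonal, and $M$ is independent of it, with independent Gaussian entries of variance $1/N$ above the blocks and zeros elsewhere. The blocks $\Lambda_j$ are single eigenvalues, except that for $\beta=1$ a pair $x\pm iy$ gives
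\[
\begin{pmatrix}x&b\\-c&x\end{pmatrix},\qquad bc=y^2,\quad b\ge c>0 .
\]
The differences $d=b-c$ are independent, with densities proportional to $d\,(d^2+4y^2)^{-1/2}e^{-Nd^2/2}$. Thus $\E d^k\le(Ck/N)^{k/2}$, and a block is within $d$ of its value at $d=0$.

(i) Condition first on $\Lambda$. By Wick's formula, a cumulant of $k$ traces is a sum of at most $(Ck)^{Ck}$ terms indexed by connected pairings. A pairing with $e$ pairs has weight $N^{-e}$ and, by Euler's formula, at most $e-k+2$ free block indices. The summand is a product of traces of words in $\Lambda_j,\Lambda_j^*$, times a constraint on the order of the indices. The total size is at most $N^{2-k}$, up to the combinatorial factor.

Now apply the law of total cumulance to the variables $d$. Suppose that the $r$ traces are split into $m\ge2$ groups. By independence, only terms in which the groups are connected through common block indices survive. This gains $N^{1-m}$. Subtracting from each summand its value at $d=0$ gains $N^{-m/2}$. The result is at most $(Cr)^{Cr}N^{2m-r+1-m-m/2}$, and $m\le r$. For $m=1$ we have the bound $(Cr)^{Cr}N^{2-r}$. This proves (i).

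(ii) The conditional moments do not depend on the order of the blocks, so we may average Wick's formula over all orders. For distinct blocks, this replaces each order constraint by a constant. Hence the conditional moments and cumulants are polynomials of bounded degree in averages $N^{-1}\sum_ig(\lambda_i)$. Here $g$ ranges over a space of bounded dimension, which may depend on $N$, and which we take to contain the constants. For $\beta=1$ its elements satisfy $g(z)=g(\bar z)$.

Any such polynomial which is $O(1)$ uniformly on $\mathcal G$ belongs to $\mathcal B$, and involves only statistics of type (B). To see this, choose points $z_j$ in the disc of radius $3$ which maximise $|\det g_i(z_j)|$ up to a factor $2$, where the $g_i$ form a basis. Pass to the basis with $g_i(z_j)=\delta_{ij}$. Then $|g_i|\le2$ on the disc and $\sum_ig_i=1$. The vectors of averages of the $g_i$ come arbitrarily close to every point of a grid of mesh at most $2/N$ in the standard simplex. A polynomial of bounded degree which is bounded on this grid has bounded coefficients in coordinates on the simplex.

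With (i), this proves (ii) for $r\ge2$, and the claim on the covariance in (iii), with $\Gamma$ its mean on $\mathcal G$.

For $r=1$, the pairings with fewer than $e+1$ free indices and the terms with coinciding indices contribute $O(1)$. The trace of a word in a $2\times2$ block and its transpose is a polynomial in $x,y^2,d^2$, so setting $d=0$ also costs $O(1)$. Uniformly on $\mathcal G$, we obtain
\[
\EG[\tr X_w|\lambda]=N\,\Pi_w+O(1),
\]
where $\Pi_w$ is a fixed polynomial in the averages of monomials $\lambda^a\bar\lambda^b$. The $O(1)$ term is covered by the argument just given. Cut off the monomials outside the disc and expand $\Pi_w$ around the expected averages. Then $\EG[T_w|\lambda]$ is the sum of a constant, a centred statistic of type (L), and an element of $\mathcal B$ of size $O(N^{-1/3})$. The constant is $O(N^{-1/3})$ because $\EG T_w=0$. For the words $+-$ and $+-+-$, only the monomials $|\lambda|^2$ and $|\lambda|^4$ occur in $\Pi_w$. This completes (ii) and (iii).
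\end{proof}

\subsection{Conclusion of the proof}

The weight $\Theta$ is not a polynomial. We handle it by the following form of the cumulant method, cf.\ \cite{SS}.

\begin{lem}\label{lem:char}
Let $\xi\in\R^2$ be centred with bounded covariance $\Sigma$, and let $Y_1,\dots,Y_q$ satisfy $\|Y_j\|_{L^{2q}}\le N^C$, with $q$ fixed. Let $r!\,\kappa_{r,I}(\theta)$ be the joint cumulant of $r$ copies of $i\theta\cdot\xi$ and the $Y_j$ with $j\in I$. Suppose that, for $r\le2\ell$ and $\theta\in\C^2$ with $|\theta|\le1$,
\[
|\kappa_{r,I}|\le N^{C-cr},\qquad|\kappa_{r,\emptyset}|\le N^{-cr}\quad\text{if }r\ge3 .
\]
Then for every $D$ there is $J$ such that, for real $|\theta|\le\ell^{1/3}$,
\[
\E\Big[e^{i\theta\cdot\xi}\prod_jY_j\Big]=e^{-\theta\cdot\Sigma\theta/2}\sum_{m=0}^J\frac1{m!}\Big(\sum_{r=3}^J\kappa_{r,\emptyset}\Big)^m\sum_\pi\prod_{I\in\pi}\sum_{r=0}^J\kappa_{r,I}+O(N^{-D}),
\]
where $\pi$ runs over the partitions of $\{1,\dots,q\}$.
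\end{lem}

\begin{proof}
Let $n=\lfloor\ell\rfloor$. The left-hand side has the same Taylor polynomial of degree $2n$ as the entire function
\[
\phi(\theta)=\exp\Big(\sum_{r=2}^{2n}\kappa_{r,\emptyset}\Big)\sum_\pi\prod_{I\in\pi}\sum_{r=0}^{2n}\kappa_{r,I}.
\]
This function is at most $e^{Cn}$ for complex $|\theta|\le\sqrt n$. Cauchy's estimate in the case $q=0$ gives $\E|\xi|^{2n}\le(Cn)^n$. Hence, for real $|\theta|\le\ell^{1/3}$, the Taylor remainders of order $n$ of both functions are at most $(C|\theta|/\sqrt n)^n$, which is smaller than any power of $N$. Truncating the sums and the exponential in $\phi$ at a large fixed $J$ costs $O(N^{-D})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fcs}]
Write $u\cdot\NN=\sum_ju_j\NN(\Omega_j)$, and put
\[
F:=\partial_{u_1}\cdots\partial_{u_p}\frac{e^{u\cdot\NN}}{\EG e^{u\cdot\NN}}\Big|_{u=0}.
\]
This is a function of the spectrum with $|F|\le CN^p$. The differences of the cumulants are generated by $\log(\E_\mu e^{u\cdot\NN}/\EG e^{u\cdot\NN})$. They are therefore polynomials in the numbers $\E_\mu F$ attached to subfamilies of the $\Omega_j$, and it suffices to prove $|\E_\mu F|\le\ell^C$.

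We claim that for every trace polynomial $P$ and every $D$,
\begin{equation}\label{eq:char}
\EG\big[FP\,e^{i\theta\cdot T}\big]=\hat n_0(\theta)\,\mathsf q(\theta)+O(N^{-D}),\qquad|\theta|\le\ell^{1/3}.
\end{equation}
Here $\hat n_0$ is the characteristic function of $n_0$, and $\mathsf q$ is a polynomial of bounded degree with coefficients $O(\ell^C)$.

First condition on a spectrum in $\mathcal G$. By Lemma~\ref{lem:cond}, Lemma~\ref{lem:char} applies to $\xi=T-\EG[T|\lambda]$ and to each monomial of $P$. Next expand the resulting exponential in $B_1$ and $B_2$. Taylor's formula controls the remainder, since the exponent has non-positive real part. Up to an error in $L^1$ of any prescribed polynomial order,
\[
\EG\big[Pe^{i\theta\cdot T}\,\big|\,\lambda\big]=e^{i\theta\cdot S-\theta\cdot\Gamma\theta/2}\sum_{|\alpha|\le C}\theta^\alpha Q_\alpha,\qquad Q_\alpha\in\mathcal B .
\]
Now multiply by $F$, and apply Lemma~\ref{lem:char} to $\xi=S$ and to each monomial of $FQ_\alpha$. Its hypotheses hold by Lemma~\ref{lem:lin}~(i). The division by $\EG e^{u\cdot\NN}$ in the definition of $F$ removes exactly the cumulants that involve only the counts $\NN(\Omega_j)$. Every remaining cumulant is either the mean of a centred statistic, or is $O(\ell^C)$ by Lemma~\ref{lem:lin}~(ii).

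The Gaussian factor obtained in this way has covariance $\Gamma+\Cov S=\Cov T+O(N^{-1/3})$. By \eqref{eq:T} and one more Taylor expansion, it can be replaced by $\hat n_0$ times a polynomial with bounded coefficients. This proves \eqref{eq:char}.

By Theorem~\ref{thm:law} with $D=p$, it remains to bound $\EG[FP\,\Theta(T)1_{|T|\le R}]$ for a trace polynomial $P$. Let $\varphi$ be a centred Gaussian density on $\R^2$ with a sufficiently small fixed variance, and put
\[
\tilde\Theta:=\Theta\cdot\big(1_{|y|\le R}*\varphi\big).
\]
Outside the shell $R/2\le|y|\le2R$, it differs from $\Theta1_{|y|\le R}$ by $O(N^{-A^2})$. By \eqref{eq:shell}, replacing one by the other changes our expectation by $O(1)$ if $A$ is large.

The function $\tilde\Theta$ is a mixture of Gaussians with a fixed covariance and total mass at most $N^{CA^2}$. Its Fourier transform is thus at most $N^{CA^2}e^{-c|\theta|^2}$, and the frequencies $|\theta|>\ell^{1/3}$ contribute less than any power of $N$. Fourier inversion and \eqref{eq:char}, with $D$ large, give
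\[
\EG\big[FP\,\tilde\Theta(T)\big]=\int_{\R^2}\tilde\Theta\,n_0\,\tilde{\mathsf q}\,dy+O(1),
\]
where $\tilde{\mathsf q}$ is a polynomial of bounded degree with coefficients $O(\ell^C)$. Since $0\le\tilde\Theta n_0\le n_1$, the integral is $O(\ell^C)$.
\end{proof}

\section{Conclusions and open questions}\label{sec:conc}

We have shown that the FCS of the GinOE and the GinUE does not rely on their integrability. For every suitable entry law, all cumulants agree with the Gaussian ones up to logarithmic terms, in the bulk, at the edge and on the real axis. Up to any power of $1/N$, the law of the entries acts on the spectrum only through a weight depending on finitely many traces.

Several questions remain. The integration by parts needs a smooth density, so random signs are not covered. Theorem~\ref{thm:law} is false for them, since their spectrum takes finitely many values, but we expect the limiting cumulants to be the same. The restriction to even $N$ in Theorem~\ref{thm:fcs} comes from the form of the GinOE kernel that we use, and the quaternion case has not been treated.

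Our errors are polynomially small, whereas the intermediate deviation regime discussed in \cite{ABES} concerns probabilities of order $e^{-c\sqrt N}$. To reach it by this method, one would need to replace \eqref{eq:L2} by bounds on moments whose order grows with $N$.

\appendix
\section{Bounds on the Ginibre kernels}\label{app}

We prove \eqref{eq:kernel} for $|z|,|w|\le\sqrt N+\ell$. Put
\[
k(z,w)=e^{-(|z|^2+|w|^2)/2}\sum_{j=0}^{N+\beta-3}\frac{(zw)^j}{j!},
\]
so that $|k|\le1$. If $z,w$ are not both in $\mathcal E$, then $|zw|\le N-2\ell\sqrt N$, and the Poisson tail bound gives
\begin{equation}\label{eq:k1}
|k(z,\bar w)|\le e^{-|z-w|^2/2}+e^{-c\ell^2}.
\end{equation}
If both are in $\mathcal E$, we sum by parts. The Poisson weights are unimodal with maximum $O(N^{-1/2})$, so $|k(z,\bar w)|\le CN^{-1/2}|1-e^{i\arg(z\bar w)}|^{-1}$. Hence
\begin{equation}\label{eq:k2}
|k(z,\bar w)|\le\frac{C\ell}{1+|z-w|}.
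\end{equation}
The GinUE kernel is $k(z,\bar w)/\pi$, so this settles $\beta=2$.

For $\beta=1$ and even $N$, we use the explicit $2\times2$ kernel of Borodin and Sinclair \cite[Theorem~8]{BS}. Let $y,y'\ge0$ be the imaginary parts of $z,w$, and put
\[
\omega(z)=e^{y^2}\erfc(\sqrt2y)^{1/2}\le C(1+y)^{-1/2}.
\]
With one exception, the modulus of each entry is at most a constant times
\[
\omega(z)\omega(w)\Big((1+|z-\bar w|)\,|k(z,\bar w)|+(1+|z-w|)\,|k(z,w)|\Big)+r(z,w)+r(w,z).
\]
Here $r(z,x)$ is zero unless $x$ is real, in which case
\[
r(z,x)=\omega(z)\,\frac{|z|^{N-1}e^{-|z|^2/2}}{2^{N/2}\,\Gamma(N/2)}\;\frac{\gamma\big(\frac{N-1}2,\frac{x^2}2\big)}{\Gamma\big(\frac{N-1}2\big)}
\]
and $\gamma$ is the lower incomplete Gamma function. Since $|z-w|\le|z-\bar w|\le|z-w|+2\sqrt{yy'}$, the terms with $k$ satisfy \eqref{eq:kernel} by \eqref{eq:k1} and \eqref{eq:k2}. The last two factors of $r$ are half the density of a $\chi_N$ variable and the distribution function of a $\chi_{N-1}$ variable. So $r\le C\omega(z)$, and $r\le Ce^{-c\ell^2}$ unless both points lie in $\mathcal E$.

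The exceptional entry belongs to two real points. It equals $j(x,x')-j(x',x)+\frac12\operatorname{sgn}(x-x')$, where
\[
j(x,x')=\frac1{\sqrt{2\pi}}\int_0^{x'}e^{-(x^2+t^2)/2}\sum_{m=0}^{N/2-1}\frac{(xt)^{2m}}{(2m)!}\,dt .
\]
It is bounded, which suffices when $x,x'\in\mathcal E$. Otherwise, the sum can be replaced by $\cosh(xt)$ at a cost $O(e^{-c\ell^2})$ in $j$. The entry then becomes $\frac12\operatorname{sgn}(x-x')\erfc(|x-x'|/\sqrt2)$, and \eqref{eq:kernel} follows.

\end{document}
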